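\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sJ}{\mathsf J}
\newcommand{\cL}{\mathcal L}
\newcommand{\pl}{\preccurlyeq}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title{Dissipative Euler flows as inviscid limits of the unforced 3D Navier--Stokes equations}
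\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which $2+\frac12$-dimensional weak solutions of the Euler equations are strong limits of smooth, unforced Navier--Stokes flows with the same symmetry. A solution with $L^2$-continuous planar part and bounded vertical part is such a limit if and only if the planar part conserves energy and the vertical part satisfies every convex entropy inequality. The viscous dissipation then converges, as a space-time measure, to the dissipation of the Euler flow.
\end{abstract}

\section{Introduction}

Kolmogorov's theory of turbulence rests on the zeroth law: the rate at which a fluid loses energy stays positive as the viscosity tends to zero. Onsager \cite{O} proposed that the limiting velocity is a weak solution of the Euler equations, too rough to conserve energy. Such weak solutions exist in abundance \cite{I,GR}. To connect them with the zeroth law, one has to know which of them are limits of viscous flows, and whether viscosity accounts for the energy they lose.

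Consider the Navier--Stokes equations without force on $\bbT^3=(\bbR/\bbZ)^3$,
\begin{equation}\label{NS3}
\rd_tu^\nu+u^\nu\cdot\nb u^\nu+\nb p=\nu\Delta u^\nu,\qquad \dv u^\nu=0 .
\end{equation}
Smooth solutions obey $\frac{d}{dt}\frac12\nrm{u^\nu}_{L^2}^2=-\nu\nrm{\nb u^\nu}_{L^2}^2$. We study the $2+\frac12$-dimensional flows $u=(v,\theta)$, which do not depend on $x_3$. Here $v$ is the planar velocity and $\theta$ the vertical one, and \eqref{NS3} becomes a system on $\bbT^2$:
\begin{equation}\label{NS}
\begin{aligned}
\rd_tv+\dv(v\otimes v)+\nb p&=\nu\Delta v,\qquad \dv v=0,\\
\rd_t\theta+\dv(\theta v)&=\nu\Delta\theta .
\end{aligned}
\end{equation}
Smooth solutions of \eqref{NS} are global. We call $u$ a \emph{strong inviscid limit} on $[0,T]$ if there are smooth solutions $u^\nu$ of \eqref{NS} such that, along some sequence $\nu\to0$,
\begin{equation}\label{conv}
u^\nu(0)\to u(0)\ \text{ in }L^2(\bbT^2),\qquad u^\nu\to u\ \text{ in }L^2((0,T)\times\bbT^2).
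\end{equation}

\medskip
\noindent Our main result characterizes these limits.

\begin{theorem}\label{main}
Let $u=(v,\theta)$ be a weak solution of \eqref{NS} with $\nu=0$. Assume that $v\in C([0,T];L^2)$, and that $\theta$ is bounded and weakly continuous in time. Then $u$ is a strong inviscid limit if and only if
\begin{enumerate}
\item[(i)] $\nrm{v(t)}_{L^2}=\nrm{v(0)}_{L^2}$ for all $t$, and
\item[(ii)] for every convex $\beta:\bbR\to\bbR$ and every $0\le\varphi\in C_c^\infty([0,T)\times\bbT^2)$,
\[
\int_0^T\!\!\int\beta(\theta)(\rd_t\varphi+v\cdot\nb\varphi)\,dx\,dt+\int\beta(\theta(0))\varphi(0)\,dx\ge0 .
\]
\end{enumerate}
In that case $u^\nu$ can be chosen for every $\nu\in(0,1)$ so that \eqref{conv} holds as $\nu\to0$ and
\begin{equation}\label{diss}
\nu|\nb u^\nu|^2\rightharpoonup D:=-\rd_t\frac{\theta^2}2-\dv\Big(\frac{\theta^2}2v\Big)
\quad\text{as measures on }[0,T)\times\bbT^2 .
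\end{equation}
\end{theorem}

The content of the theorem is the sufficiency of (i) and (ii). No further constraint hides in the viscous equations. In particular, every H\"older continuous Euler flow satisfying these two conditions is realized, and viscosity removes its energy at exactly the right places and times. The theorem does apply to dissipative flows.

\begin{corollary}\label{cor}
For every $T>0$ there are solutions as in Theorem \ref{main} that satisfy (i) and (ii) and have $D\ne0$. For them, $\liminf_{\nu\to0}\nu\int_0^T\nrm{\nb u^\nu}_{L^2}^2\,dt>0$.
\end{corollary}

\begin{remark}
Jeong and Yoneda \cite{JY} proved that vortex stretching enhances dissipation in \eqref{NS}. Their data oscillate more and more as $\nu\to0$ and do not converge strongly. Anomalous dissipation with convergent data was obtained for \eqref{NS} with a body force, starting with Bru\`e and De Lellis \cite{BD}; see also \cite{BCCDS,CP}. For passive scalars see \cite{DEIJ,AV,EL}, and \cite{BSW}, where the velocity is a weak Euler flow. These works construct particular examples. Buckmaster and Vicol \cite{BV} realized arbitrary H\"older continuous Euler flows as inviscid limits, but their approximations are weak solutions that are not known to satisfy the energy inequality. The necessity of (i) is due to Lanthaler, Mishra and Par\'es-Pulido \cite{LMP}; see also \cite{DP}.
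\end{remark}

\begin{remark}
The data $u^\nu(0)$ depend on $\nu$. This cannot be avoided in general, since one fixed datum can select a single limit \cite{BTW}. We do not obtain H\"older bounds uniform in $\nu$, and we do not treat flows without the symmetry.
\end{remark}

\begin{remark}
The proof first realizes $\theta$ by stirring with a planar field $w$ that solves the Euler equations up to a small stress. The main task is to remove that stress. We replace $w$ by many weak vortices and add one very fast dipole of small energy. The dipole bounces between the vortices and pushes them apart. Its itinerary, which is encoded in the initial datum, reproduces the stress. Finally, a hyperbolic cascade of shears carries unwanted oscillations of $\theta$ down to the viscous scale.

Several ideas come from elsewhere. Shnirelman \cite{S} steered planar flows by small forces. Driving slow variables by an itinerary of a fast subsystem is due to Br\"annstr\"om and Gelfreich \cite{BG}, and fast dipoles appear in the convex integration scheme of \cite{BCK}. Our confinement lemma is in the tradition of \cite{MP,M}. We also use concentrated waves \cite{MS}, alternating piecewise linear shears \cite{EL}, the maximal function method of \cite{CD}, eigenvalue counting in the spirit of \cite{W}, and a path-crossing argument like those of \cite{PZ}.
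\end{remark}

\medskip
\noindent\textbf{Notations.} We write $\nrm\cdot$ for the $L^2(\bbT^2)$ norm, $x^\perp=\sJ x=(-x_2,x_1)$, and $\hat x=x/|x|$. The Green function of $-\Delta$ on $\bbT^2$ is $G$. The Biot--Savart kernel is $K=-\nb^\perp G$, and $K_0(x)=x^\perp/(2\pi|x|^2)$ is its planar version. We let $\mathcal R$ be a Fourier multiplier of order $-1$, with values in symmetric matrices, such that $\dv\mathcal Rf=f$ when $f$ has mean zero. As usual, $A\lesssim B$ means $A\le CB$.

\section{Proof of the main theorem}

After a Galilean transformation and an affine change of $\theta$, we may assume that $v$ has mean zero and $0\le\theta\le1$. It is useful to allow approximate solutions. Let $v\in C([0,T];L^2)$ and $0\le\theta\le1$, with $\theta(t)\to\theta(0)$ in $L^2$ as $t\downarrow0$. We call $(v,\theta)$ a \emph{$\delta$-solution} if, for some $\nu_0\ge0$, the first line of \eqref{NS} holds with viscosity $\nu_0$,
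\[
\rd_t\beta(\theta)+\dv(\beta(\theta)v)\le\nu_0\Delta\beta(\theta)\quad\text{for all convex }\beta,
\]
and
\[
\nu_0\nrm{\nb v(t)}+\nu_0\nrm{\nb\theta(t)}+\big|\nrm{v(t)}^2-\nrm{v(0)}^2\big|\le\delta\quad\text{for all }t.
\]
The gradient terms are omitted if $\nu_0=0$. A solution satisfying (i) and (ii) is a $\delta$-solution for every $\delta$.

\begin{proposition}\label{prop}
Given $T_0$ and a small $\eta>0$, there is $\delta>0$ with the following property. If $(v,\theta)$ is a $\delta$-solution on $[0,T]$ with $T\le T_0$, then for every small $\nu$ there is a smooth solution $(v^\nu,\theta^\nu)$ of \eqref{NS} with $0\le\theta^\nu\le1$ and
\[
\sup_{t\le T-\eta}\nrm{v^\nu-v}^2+\nrm{\theta^\nu(0)-\theta(0)}^2+\int_0^{T-\eta}\nrm{\theta^\nu-\theta}^2dt\le C(T_0)\,\eta .
\]
On $[0,T-\eta]$ it is a $\delta_\nu$-solution, where $\delta_\nu\to0$ as $\nu\to0$.
\end{proposition}

We work on $[0,T']$ with $T'=T-\eta/2$, and put $E_0=\nrm{v(0)}^2$.

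\subsection{Choice of the vertical velocity}\label{s1}

\emph{Phases.} Let $n=\lceil1/\eta\rceil$ and $\beta_i(s)=(s-i/n)_+$. The hat functions $\chi_i=n(\beta_{i-1}-2\beta_i+\beta_{i+1})$, $0\le i\le n$, sum to one on $[0,1]$. Let an overline denote mollification in space and forward in time, at a sufficiently small scale. Put $D_t=\rd_t+\bar v\cdot\nb$, $c_0=\eta/(n+1)$, and
\[
f_i=(1-\eta)\overline{\chi_i(\theta)}+c_0,\qquad
q_i=(1-\eta)\Big(\overline{\chi_i(\theta)v}-\overline{\chi_i(\theta)}\,\bar v-\nu_0\nb\overline{\chi_i(\theta)}\Big).
\]
The inequalities for the $\beta_i$ give smooth functions $m_i\ge0$, vanishing unless $0<i<n$, such that
\begin{equation}\label{phase}
D_tf_i+\dv q_i=2m_i-m_{i-1}-m_{i+1},\qquad \sum f_i=1,\qquad\sum q_i=0 .
\end{equation}
Thus equal amounts of the values $(i\pm1)/n$ merge into the value $i/n$ at rate $m_i$. Since $v\in C_tL^2$, we have
\begin{equation}\label{vbar}
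\rd_t\bar v+\dv(\bar v\otimes\bar v+R)+\nb p=0,
\end{equation}
where $R$ is smooth and, uniformly in $t$,
\[
\nrm R_{L^1}+\nrm{\bar v-v}^2+\big|\nrm{\bar v}^2-E_0\big|+n^{-1}\nrm{q_i}\lesssim\delta .
\]
Moreover, $\sum\chi_i(\theta)(i/n-\theta)^2\le n^{-2}$. Hence
\begin{equation}\label{var}
\int\sum_i f_i(0)\,(i/n-\theta(0))^2dx+\int_0^{T'}\!\!\int\sum_if_i\,(i/n-\theta)^2dx\,dt\lesssim\eta .
\end{equation}

\emph{Splitting.} Divide $[0,T']$ into steps $[t_k,t_{k+1}]$ of length $\Delta t$, and put $t_k^*=t_k+\frac23\Delta t$. Let $\phi_k$ solve $D_t\phi_k=0$, with $\phi_k(t_k)$ equal to $x_1$ for even $k$ and to $x_2$ for odd $k$. Let $\alpha_k(t)$ be a bounded smooth bump in the first third of step $k$, with integral $2\Delta t$. Starting from $f_i(0)$, define $\tilde f_i$ on step $k$ by
\[
D_t\tilde f_i+\alpha_k\dv\big((q_i\cdot\nb^\perp\phi_k)\nb^\perp\phi_k\big)=0,
\]
with a jump $\Delta t\,(2m_i-m_{i-1}-m_{i+1})$ at time $t_k^*$. Along trajectories of $\bar v$ this is a Riemann sum for \eqref{phase}, so $\tilde f_i\to f_i$ uniformly as $\Delta t\to0$. Fix $\Delta t$ so small that \eqref{var} holds for $\tilde f_i$, that $\tilde f_i\ge c_0/2\ge2\Delta t\,m_i$, and that $\nb\phi_k$ is close to a coordinate vector on $[t_{k-1},t_{k+1}]$.

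Put $F_i=\sum_{j\le i}\tilde f_j$ and $F_{-1}=0$. Let $\Theta^\sharp(t,x,y)$ be $1$-periodic in $y$ and equal to $i/n$ for $F_{i-1}\le y<F_i$. Let $\Theta$ be its mollification in $y$ at a scale $\varsigma<c_0/8$. We now build a stream function $\psi^0$ and a scalar $\vartheta$, which oscillate at a scale $h$ with $1/h\in\mathbb N$. The number $h$ is chosen last.

\emph{First third: moving the layers.} Let $b_0$ be a $1$-periodic bump, equal to one for $|y|\le c_0/8$ and to zero for $c_0/4\le|y|\le1/2$. Put $P_i=\alpha_k\sum_{j\le i}q_j\cdot\nb^\perp\phi_k$ and
\[
\psi^0=h\sum_{i<n}P_i\,b_0(\phi_k/h-F_i),\qquad \vartheta=\Theta(t,x,\phi_k/h).
\]
Near the $i$-th interface we have $\psi^0=hP_i$, and $D_tF_i=\nb^\perp P_i\cdot\nb\phi_k$. Therefore
\begin{equation}\label{ideal}
D_t\vartheta+\nb^\perp\psi^0\cdot\nb\vartheta=O(h),
\end{equation}
and
\begin{equation}\label{cheap}
\nrm{\nb\psi^0}\le C(\eta)\delta+O(h),\qquad|\psi^0|+|D_t\psi^0|=O(h).
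\end{equation}

\emph{Second third: rearranging the layers.} Let $g_1(x,y_1)$ and $g_+(x,y_2)$ be $\Theta^\sharp$ just before and just after the jump at $t_k^*$. Inside the $i$-th layer of $g_+$, replace a sublayer of thickness $2\Delta t\,m_i$ by a fine alternation of the values $(i\pm1)/n$, in equal amounts. Call the result $g_2(x,y_2)$. For each $x$, the functions $g_1$ and $g_2$ are equimeasurable on the torus $\bbT^2_y$.

Of two bounded equimeasurable functions on $\bbT^2$, one can be carried arbitrarily close to the other in $L^2$ by a smooth Hamiltonian flow. Indeed, they are approximated by step functions that differ by a permutation of grid squares. A permutation is a product of exchanges of adjacent squares, and the half-turn of a rectangle is a limit in measure of smooth flows. We apply this on small squares in $x$, with cutoffs. We obtain a smooth $\Psi(t,x,y)$, supported in the second third, such that the solution of
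\[
\rd_tZ+\nb_y^\perp\Psi\cdot\nb_yZ=0
\]
that starts from the mollified $g_1$ ends within $O(\varsigma^{1/2})$ of $g_2$ in $L^2_{x,y}$. Let $\tilde x(t,x)$ be the position at time $t_k^*$ of the trajectory of $\bar v$ through $(t,x)$. With $y=(\phi_k,\phi_{k+1})/h$, put
\[
\psi^0=\frac{h^2\,\Psi(t,\tilde x,y)}{\nb^\perp\phi_k\cdot\nb\phi_{k+1}},\qquad\vartheta=Z(t,\tilde x,y).
\]
The chain rule gives \eqref{ideal} and \eqref{cheap} again.

\emph{Last third: merging.} Here $\psi^0=0$ and $\vartheta=\Theta(t,x,\phi_{k+1}/h)$. So $\vartheta$ jumps at $t_k^*$ from a function $g$ to a function $g'$, and is then transported by $\bar v$. The jump will be produced by viscosity, during a short \emph{window} $[t_k^*,t_k^*+\tau]$.

Let $\mu=(7+\sqrt{45})/2$, and let $\mathbf e$ be a unit eigenvector, with eigenvalue $-1/\mu$, of
\begin{equation}\label{matrix}
\begin{pmatrix}1&0\\-3&1\end{pmatrix}\begin{pmatrix}1&3\\0&1\end{pmatrix}.
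\end{equation}
It is parallel to neither axis. Put $\mathcal A_\ell g=\int_0^1g(\cdot+r\ell\mathbf e)\,dr$ and $C_v=1+\nrm{\bar v}_{C^3}$. We can choose $M\in\mathbb N$, $\ell=h\ell'$ and $\tau$ so that, in every window and for all small $h$,
\begin{equation}\label{window}
\nrm{\mathcal A_\ell g-g'}+M\ell\Lip g'+M^{-1/2}+C_v\tau(1+\ell\Lip g)\le\eta\,\Delta t .
\end{equation}
To see this, first take $\varsigma$ small and $M$ large. Next take $\ell'\ll\varsigma/M$ with $1/(M\ell')\in\mathbb N$. As $h\to0$, the operator $\mathcal A_\ell$ becomes an average in $y$ over a segment that is transversal to the layers of $g_2$. So the first term is small once the alternation in $g_2$ is fine enough. This fixes $\Psi$ and a bound for $\ell\Lip g$. Then take $\tau$ small.

Since the $y$-distribution of $Z$ does not change in time, \eqref{var} gives, for small $\varsigma$ and $h$,
\begin{equation}\label{idealclose}
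\nrm{\vartheta(0)-\theta(0)}^2+\int_0^{T'}\nrm{\vartheta-\theta}^2dt\lesssim\eta .
\end{equation}

\subsection{Choice of the planar velocity}\label{s2}

Put
\[
J=\lfloor(\log1/\nu)^{1/4}\rfloor,\qquad\lambda=\mu^J,\qquad\alpha=1/100 .
\]
We write $A\pl B$ if $A\le C\lambda^CB$ with $C$ independent of $\nu$.

\emph{The cascade.} In each window we place consecutive rounds $j=0,\dots,J+J^4$. With $j'=\min(j,J)$, let
\[
\ell_j=\frac{M\ell}{\lceil\mu^{(1-\alpha)j'}\rceil},\qquad\tau_j=\frac\tau8\,\mu^{-(1-2\alpha)j'},\qquad s_j=\frac{\mu^{-\alpha j'}}M .
\]
Round $j$ consists of two shears, each of duration $\tau_j$. During a shear, let $\phi$ solve $D_t\phi=0$, starting from $x_2$ in the first shear and from $x_1$ in the second. The stream function is
\[
\psi=-3\chi_j(t)\,\ell_j^2\,\Sigma_j(\phi/\ell_j).
\]
Here $\Sigma_j$ is smooth and $1$-periodic, $|\Sigma_j|+|\Sigma_j'|\lesssim1$, $\Sigma_j''\le1$, and $\Sigma_j''=1$ outside $[0,s_j]+\bbZ$. The bump $\chi_j\ge0$ has integral one, and equals its maximum outside a set of measure $s_j\tau_j$. Both are taken with the natural bounds on their derivatives.

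The sets $\{\phi/\ell_j\in[0,s_j]+\bbZ\}$ are the \emph{strips}. Their width is $s_j\ell_j\approx\ell\mu^{-j'}$. Off the strips,
\begin{equation}\label{offstrip}
\nb\nb^\perp\psi=B(t)+O(C_v\tau_j\chi_j),
\end{equation}
where $B=3\chi_je_1\otimes e_2$ in the first shear and $B=-3\chi_je_2\otimes e_1$ in the second. So the equation $\dot z=Bz$ has the propagator \eqref{matrix} over each round. Also,
\begin{equation}\label{cheap2}
|\nb\psi|+|\psi|+|D_t\psi|=O(h)\,\mu^{-\alpha j'} .
\end{equation}

\emph{The stress.} For $b=\nb^\perp\psi$, with any stream function $\psi$, we have
\[
\rd_tb+\dv(\bar v\otimes b+b\otimes\bar v)=\nb^\perp D_t\psi+2b\cdot\nb\bar v .
\]
The $H^{-1}$ norm of the right side is at most $C\nrm{D_t\psi}+C_v\nrm\psi$, up to an absolute factor. Let $w^0$ be the sum of $\bar v$, $\nb^\perp\psi^0$ and the shears with $j\le c_1J$, where $c_1>0$ is a small absolute constant. By \eqref{vbar}, \eqref{cheap} and \eqref{cheap2}, we can fix $\delta=\delta(\eta)$ and then $h\ll\eta$ so that
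\begin{gather*}
\rd_tw^0+\dv(w^0\otimes w^0+R^0)+\nb p=0,\\
\nrm{R^0}_{L^1}+\big|\nrm{w^0}^2-E_0\big|+\nrm{w^0-v}^2\le\eta .
\end{gather*}
We also take $h$ so small that the right side of \eqref{ideal} is at most $\eta$. From now on only $\nu$ varies, and constants may depend on the choices made so far. The $C^m$ norms of $w^0$ and $R^0$ are $\lesssim\mu^{C_mc_1J}$, with $C_m$ absolute. We choose $c_1$ so that all factors of this kind in the next paragraph are at most $\lambda^{1/100}$.

\emph{The waves.} Let $\xi$ run over $e_1,e_2,e_1\pm e_2$. Then $\sum\xi^\perp\otimes\xi^\perp=3\,\mathrm{Id}$, and $R^0=\sum l_\xi(R^0)\,\xi^\perp\otimes\xi^\perp$ with linear forms $l_\xi$. Define
\[
a_\xi^2=l_\xi(R^0)+C(\eta^2+|R^0|^2)^{1/2}+c(t)\ge\eta .
\]
We choose $c(t)\ge0$ so that $\nrm{w^0}^2+\sum|\xi|^2\nrm{a_\xi}^2$ equals a constant $E=E_0+C'\eta$, where $C$ and $C'$ are absolute. Let $\Lambda=\lceil\lambda^{1/4}\rceil$. Let $\Phi$ be a $1$-periodic rescaled bump, supported on an interval of length $1/\Lambda$, with $\int_0^1(\Phi')^2=1$. Put
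\[
W=\nb^\perp\Big(\Lambda^{-1}\sum_\xi a_\xi\,\Phi(\Lambda\xi\cdot x)\Big).
\]
Then, for large $\lambda$,
\begin{equation}\label{waves}
\nrm W^2\le C''\eta,\qquad\nrm W_{L^1}\lesssim\lambda^{-1/10},\qquad\nrm{\nb W}_{L^\infty}\lesssim\lambda^{2/3},
\end{equation}
with $C''$ absolute. Let $w$ be the sum of $w^0$, $W$ and the remaining shears. We claim that
\begin{equation}\label{ER}
\rd_tw+\dv(w\otimes w+S)+\nb p=0,\qquad\nrm S_{L^1}+\big|\nrm w^2-E\big|\lesssim\lambda^{-c}
\end{equation}
for some $c\in(0,1/10)$, where each derivative of $w$ and $S$ is $\pl1$.

Indeed, the remaining shears contribute $O(\lambda^{-\alpha c_1})$ by \eqref{cheap2}. The field $\rd_tW$ is small in $H^{-1}$. The products of $W$ with the other fields are small in $L^1$. So are the products of two waves of different directions, because $\nrm{\Phi'}_{L^1}^2\lesssim1/\Lambda$. Up to small terms, what remains of $W\otimes W$ is $R^0$, a multiple of the identity, and the tensors $a_\xi^2((\Phi')^2-1)\,\xi^\perp\otimes\xi^\perp$. The divergence of such a tensor is $((\Phi')^2-1)(\xi^\perp\cdot\nb a_\xi^2)\,\xi^\perp$. This is small in $H^{-1}$, since $(\Phi')^2-1$ has a bounded periodic primitive. Here ``small'' means bounded by a negative power of $\lambda$. Applying $\mathcal R$ gives $S$, and the energy is computed in the same way.

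Finally, put
\[
\Omega=3\max\chi_J+\lambda^{3/4},\qquad\rho=\Omega+\curl w .
\]
Both kinds of shear have vorticity $-3\chi_j\big(\Sigma_j''|\nb\phi|^2+\ell_j\Sigma_j'\Delta\phi\big)$. Together with \eqref{waves}, this gives $\rho\ge1$ everywhere. It also shows that, in each shear with $j\ge J$,
\begin{equation}\label{rhosmall}
\int\!\!\int_{\text{off the strips}}\rho\,dx\,dt\lesssim\tau_J\lambda^{3/4}+s_J\lesssim\lambda^{-\alpha}.
\end{equation}

The next three subsections remove the stress.

\begin{proposition}\label{shadow}
For each fixed $k_0$ and all small $\nu$, the first line of \eqref{NS} has a smooth solution $v^\nu$ such that, uniformly on $[0,T-\eta]$,
\begin{gather*}
\nrm{v^\nu-w}\to0,\qquad\nrm{v^\nu-w}_{L^1}\le\lambda^{-k_0},\\
\nrm{\curl v^\nu}_{L^\infty}\le\nu^{-1/2},\qquad\nrm{(\Omega+\curl v^\nu)_-}_{L^1}\le1 .
\end{gather*}
\end{proposition}

\subsection{Choice of the vortices}\label{s3}

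Adding a gradient to \eqref{ER}, we replace $S$ by $S+4(|S|^2+\lambda^{-2})^{1/2}\mathrm{Id}$. Let $L=\lambda^{C_0}$ bound $\Omega$ and the first ten derivatives of $w$ and $S$. Let $N=\lceil\lambda^{C_1}\rceil$, with $C_1$ large in terms of $C_0$ and $k_0$. Put
\[
\gamma=\Omega/N,\qquad h_0=N^{-1/20},\qquad\kappa=\lambda^{-c/2},\qquad\Gamma=(2\pi\kappa)^{1/2}.
\]
For $x\in(\bbR^2)^N$ let $H(x)=\gamma^2\sum_{i<j}G(x_i-x_j)$. Point vortices of circulation $\gamma$ move by $\gamma\dot x=-\sJ\nb H$. We write $|F|_1=\sum|F_i|$ and $\mathcal E=\{\xi\in(\bbR^2)^N:\sum\xi_i=0\}$. An \emph{edge} is a function $e(x)=x_j+m-x_i$ with $m\in\bbZ^2$, where $m\ne0$ if $i=j$.

\begin{lemma}\label{ref}
There is a smooth path $X(t)$ with $\dot X\in\mathcal E$ and $|\dot X|+|\ddot X|\pl1$ such that, for all $t\in[0,T']$:
\begin{enumerate}
\item[(a)] The points $X_i$ are $N^{-3}$-separated on $\bbT^2$. The horizontal or the vertical closed geodesic through $X_1$ stays $N^{-3}$ away from all the other points.
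\item[(b)] $\nrm{\gamma\sum\delta_{X_i}-\rho}_{H^{-3}}\le L^CN^{-1/2}$ and $|H(X)-\frac12\nrm w^2|\le\lambda^{-1}$.
\item[(c)] Put $F=\nb H(X)-\gamma\sJ\dot X\in\mathcal E$. There is a nonnegative combination $\cL^\sharp$ of functions $|e|$, with $h_0\le|e(X)|\le2h_0$, such that $\cL^\sharp(X)\lesssim\lambda^{-c}$ and $|\nb\cL^\sharp(X)-F|_1\lesssim\lambda^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f=-\dv S$, $V=w+f^\perp/\rho$ and $\varrho=\rho/\Omega$. The curl of \eqref{ER} is $\rd_t\rho+\dv(\rho V)=0$, and $\int\rho V=0$. Let $Y_i$ be the trajectories of $V$ from independent random points with density $\varrho(0)$. At each time they are independent with density $\varrho(t)$. Let $\pi_N$ be their empirical measure, and let $\sigma=N^{-2}\sum_{i\ne j}\dist(Y_i,Y_j)^{-3/2}$. We have
\begin{gather*}
\bbE\nrm{\pi_N-\varrho}_{H^{-2}}^2\lesssim N^{-1},\qquad\nrm{\rd_t(\pi_N-\varrho)}_{H^{-3}}\le L^C\nrm{\pi_N-\varrho}_{H^{-2}},\\
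\bbE\,\sigma\le L^C,\qquad|\dot\sigma|\le L^C\sigma .
\end{gather*}
So, with probability at least $3/4$,
\begin{equation}\label{lln}
\sup_t\nrm{\pi_N-\varrho}_{H^{-3}}\le L^CN^{-1/2},\qquad\sup_t\sigma\le L^C .
\end{equation}
The second bound gives the separation. At a fixed time, both geodesics through $Y_1$ pass within $2N^{-3}$ of other points with probability at most $L^CN^{-4}$. A union bound over $L^CN^3$ times gives the rest of (a) with high probability. Fix such a realization, and let $X_i=Y_i-\int_0^tN^{-1}\sum_j\dot Y_j$. The shift is $O(L^CN^{-1/2})$ in $C^1$.

Split $G$ and $K$ smoothly at distance $h_0$. The second bound in \eqref{lln} controls the near parts, and the first controls the far parts. We get
\[
\big|H(Y)-\tfrac12\nrm w^2\big|+\gamma\sum_i\Big|\gamma\sum_{j\ne i}K(Y_i-Y_j)-w(Y_i)\Big|\le L^CN^{-1/40}.
\]
This proves (b), and shows that $\sum_i|F_i-\gamma(f/\rho)(Y_i)|\le L^CN^{-1/40}$.

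For (c), let $\chi\ge0$ be a radial bump in $\{1\le|z|\le2\}$ with $\frac12\int\chi|z|\,dz=1$. Put $m(x,z)=\chi(z)\,(4\hat z\cdot S(x)\hat z-\tr S(x))$. It is nonnegative because of the term added to $S$. It is even in $z$, and $\frac12\int m\,z\otimes\hat z\,dz=S$. Give the edge that joins two nearby points $x$ and $y$ of the configuration the weight
\[
\frac{m\big(\frac{x+y}2,\frac{x-y}{h_0}\big)}{N^2h_0^3\,\varrho(x)\varrho(y)} .
\]
By \eqref{lln}, sums over $y$ may be replaced by integrals with error $L^CN^{-1/5}$. A Taylor expansion in $h_0$ then gives
\begin{gather*}
\cL^\sharp(X)=\int\tr S+O(L^Ch_0),\\
N\nb_i\cL^\sharp(X)=-(\dv S/\varrho)(Y_i)+O(L^Ch_0).\qedhere
\end{gather*}
\end{proof}

Fix $t$, and write $X=X(t)$. An edge with $|e(X)|\le4$ is \emph{clear} if its segment stays more than $N^{-20}$ away from all points of $\{X_l\}+\bbZ^2$ other than its ends. A \emph{length} is a nonnegative combination of functions $|e|$ over clear edges. By Lemma \ref{ref}(a), the constant function $1$ is a length. Put
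\[
p(x)=\exp\big(-(H(x)-H(X(0)))/\kappa\big).
\]
By Lemma \ref{ref}(b) and \eqref{ER}, $p(X)=1+o(1)$.

\begin{lemma}\label{lengths}
The clear edges connect all $N$ points. There are lengths $\cL^\omega$, $\omega\in[0,1]$, with weights $\pl1$, such that at $X$
\[
p\cL^\omega=\kappa,\qquad\sJ\nb(p\cL^\omega)=\gamma\dot X,\qquad\nb^2(p\cL^\omega)=A^0+\omega A^1,
\]
where $A^1$ is positive definite on $\mathcal E$ and $|(A^1|_{\mathcal E})^{-1}|\pl1$.
\end{lemma}

\begin{proof}
Let $|e(X)|\le3$. Among the chains of edges $e_l$ with the same ends as $e$ in the plane, minimize $\sum(|e_l|-3N^{-20})$. Inserting a point that lies within $N^{-20}$ of a segment lowers this sum. So every edge of the minimizer is clear, which proves connectedness. By separation, the chain has $\lesssim N^3$ edges, and its total length is $|e|+O(N^{-17})$. Hence the angles $\alpha_l$ between $e_l$ and $e$ satisfy $|\alpha_l|\lesssim N^{-7}$, and
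\begin{equation}\label{chain}
\Big|\nb\sum|e_l|-\nb|e|\Big|_1\lesssim\sum|\alpha_l|\lesssim N^{-4}.
\end{equation}

For $i\ge2$, join $X_i$ to the four translates of $X_1$ that are nearest to $X_i\pm2e_1$ and $X_i\pm2e_2$. These directions lie within $21^\circ$ of the four half-axes. So every $F'\in\mathcal E$ is the gradient of a nonnegative combination of such edges, with total weight $\lesssim|F'|_1$. Replacing the edges by chains changes the gradient by at most $|F'|_1/2$. Iterating, we find that
\begin{equation}\label{span}
F'=\nb\cL(X)\quad\text{for a length $\cL$ with }\cL(X)\lesssim|F'|_1 .
\end{equation}
Now replace the edges of $\cL^\sharp$ by chains. Their total weight is at most $1/h_0$, so \eqref{chain} and \eqref{span} yield a length $\cL^F$ with $\nb\cL^F(X)=F/p(X)$ and $\cL^F(X)\lesssim\lambda^{-c}\ll\kappa$.

Next, take the sum of all clear $|e|$, and cancel its gradient using \eqref{span}. The Hessian of $|e|$ is the nonnegative form $|\hat e^\perp\cdot(\xi_j-\xi_i)|^2/|e|$. Let $Q$ be the Hessian of the resulting length. Summing along the chains that join $X_i$ to the four translates of $X_1$ gives
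\[
|\xi_i-\xi_1|\le C\lambda^CQ(\xi)^{1/2}+CN^{-4}\max_l|\xi_l| .
\]
Thus $|\xi|^2\pl Q(\xi)$ on $\mathcal E$. Rescale this length to a length $\cL^*$ with $\cL^*(X)=\kappa/4$, and put
\[
\cL^\omega=\cL^F+\omega\cL^*+\big(\kappa/p(X)-\cL^F(X)-\omega\kappa/4\big).
\]
The constant in brackets is positive. The identities follow from $\nb p=-p\nb H/\kappa$, with $A^1=p(X)\nb^2\cL^*(X)$.
\end{proof}

Put $\eps=e^{-J^2}$, which is smaller than every power of $\lambda^{-1}$. Divide $[0,T']$ into slots $[\bar t_k,\bar t_{k+1}]$ of equal length $\varpi\approx\eps^{1/2}$. Let $\cL_k$ be the length $\cL^\omega$ at time $\bar t_k$, and let $A_k=\nb^2(p\cL_k)(X(\bar t_k))$. The linearized motion around $X$ may be very unstable. A good choice of $\omega$ nevertheless gives it a right inverse of polynomial size.

\begin{lemma}\label{inverse}
There are $\omega\in[0,1]$ and a linear map $\mathcal G$ that assigns to each sequence $(r_k)$ a solution $(\xi_k)$ of
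\begin{equation}\label{rec}
\xi_{k+1}=\exp(\varpi\sJ A_k/\gamma)\,\xi_k+\varpi r_k
\end{equation}
with $\max|\xi_k|\pl\max|r_k|$.
\end{lemma}

\begin{proof}
Regard $A=A^0+\omega A^1$ as a step function of time. It suffices to solve $\xi'=\gamma^{-1}\sJ A\xi+r$ with $\nrm\xi_{L^\infty}\pl\nrm r_{L^\infty}$. The matrices $A$ are symmetric and vanish on $\mathcal E^\perp$, where the equation is trivial. On $T'$-periodic functions with values in $\mathcal E$, consider
\[
\mathcal T=(A^1)^{-1/2}\Big(-\gamma\sJ\frac d{dt}-A^0\Big)(A^1)^{-1/2}.
\]
It is self-adjoint in $L^2$ and has compact resolvent. If $(A^1)^{1/2}\xi$ lies in its spectral subspace for $[-1,2]$, then $\nrm{\xi'}_{L^2}\pl\nrm\xi_{L^2}$. Such functions $\xi$ project injectively onto the trigonometric polynomials of some degree $\pl1$. Hence $\mathcal T$ has $\pl1$ eigenvalues in $[-1,2]$, and there is $\omega\in[0,1]$ with $\nrm{(\mathcal T-\omega)^{-1}}\pl1$. This solves the equation with a bound in $L^2$. The equation then gives the bound in $H^1$, and so in $L^\infty$.
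\end{proof}

\subsection{Estimate of the vortex cores}\label{s4}

Put $a=e^{-J^3}$. It is smaller than every power of $\eps$, and $\nu$ is smaller than every power of $a$. Consider $N+2$ vortices with circulations $\gamma_i\in\{\gamma,\pm\Gamma\}$. Initially, let $\rho_i$ be the uniform probability density on a disc of radius $a$ in $\bbR^2$, mollified at scale $\nu$. Let $v^\nu$ be the Navier--Stokes flow with datum $K*\sum\gamma_i\rho_i$. Let $\rho_i$ evolve on $\bbR^2$ by advection and diffusion with this velocity. Then $v^\nu=K*\sum\gamma_i\rho_i$ at all times, and each periodized $\rho_i$ is bounded by $1/(\pi a^2)$. The centers $z_i=\int x\rho_i$ depend continuously on their initial positions.

\begin{lemma}\label{cores}
As long as $t\le2T$ and the centers stay $\eps^2$-separated on $\bbT^2$, each $\rho_i$ has mass at most $\nu^{1/2}$ outside $B(z_i,a^{1/5})$, and
\begin{equation}\label{ode}
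\Big|\dot z_i-\sum_{j\ne i}\gamma_jK(z_i-z_j)\Big|\le\eps^{10}.
\end{equation}
\end{lemma}

\begin{proof}
Put $r=a^{1/5}$. In this proof $\Lambda$ denotes a fixed power of $1/\eps$ that may change from line to line. A quantity is \emph{negligible} if it is bounded by a positive power of $\nu$. We assume the bound on the tails up to time $t$, and improve it. Since $|v^\nu|\lesssim a^{-2}$, the contribution of the tails to any fixed moment is negligible.

\emph{The external field.} Let $K_{ii}$ be a smooth, odd, compactly supported, divergence-free field that equals $K-K_0$ near $0$. For $j\ne i$, let $K_{ij}$ be obtained from $K$ by smoothing $G$ within distance $\eps^2/4$ of $\bbZ^2$. Put $U_i=\sum_j\gamma_jK_{ij}*\rho_j$. The field $v^\nu-\gamma_iK_0*\rho_i-U_i$ is $O(a^{-2})$ everywhere, and it is negligible on $B(z_i,r)$. As $K_0$ is odd, $\dot z_i=\int U_i\rho_i$ up to a negligible error. This gives \eqref{ode}. Symmetrizing the self-interaction also gives $|\frac d{dt}\int\varphi\rho_j|\le\Lambda\nrm\varphi_{C^2}$ for any $\varphi$.

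Drop the index $i$ on $\rho_i$, and use the coordinate $y=x-z_i$, so that $\int y\rho=0$. Define $\Psi$ by
\[
\nb^\perp\Psi=U_i(z_i+y)-\int U_i\rho_i,\qquad\Psi(t,0)=0.
\]
By the last estimate, the first two spatial derivatives of $\Psi$ and of $\rd_t\Psi$ are bounded by $\Lambda$. Up to negligible errors, $\rho$ moves with the velocity $\gamma_iK_0*\rho+\nb^\perp\Psi$.

\emph{The second moment.} Let $I=\int|y|^2\rho$ and $\mathcal I(\rho)=\iint\log|y-y'|\,\rho\rho$. Let $\mathcal D=\mathcal I(\rho)-\mathcal I(\rho^*)$, where $\rho^*$ is the uniform density on a disc of radius $a$. Then $\mathcal D(0)$ is negligible, and
\[
\frac d{dt}\Big(\frac{\gamma_i}{4\pi}\mathcal I(\rho)+\int\Psi\rho\Big)=\int\rd_t\Psi\,\rho+\text{negligible}.
\]
The linear parts of $\Psi$ and $\rd_t\Psi$ integrate to zero. So $\mathcal D\le\Lambda\sup I+\text{negligible}$, and in particular $\mathcal D\le1$.

We claim that $\rho$ has mass at most $\mathcal D$ outside some ball $B(y_0,C_2a)$. Rescale so that $a=1$, and choose $y_0$ with $\int\log|y_0-y|\,\rho\le\mathcal I(\rho)\le C$. As $\rho\le1/\pi$, we have $\int\log(2+|y-y_0|)\,\rho\le C$. In particular, half of the mass lies within a bounded distance of $y_0$. Let $\rho_1$ be the part of $\rho$ in $B(y_0,C_2)$, and let $m$ be the mass of the rest. Move this mass into $B(y_0,2)$, keeping the density below $1/\pi$, and call the result $\tilde\rho$. By the Riesz rearrangement inequality and the bathtub principle, $\mathcal I(\tilde\rho)\ge\mathcal I(\rho^*)$. The logarithmic potential of $\rho_1$ is at most $C$ on $B(y_0,2)$, and at least $\frac12\log C_2-C$ outside $B(y_0,C_2)$. The self-interaction of the moved mass is at least $-Cm$ before the move and at most $Cm$ after it. Hence
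\[
\mathcal D\ge\mathcal I(\rho)-\mathcal I(\tilde\rho)\ge m(\log C_2-C)\ge m
\]
for large $C_2$, as claimed.

It follows that $I\le C_2^2a^2+9r^2\mathcal D+\text{negligible}$. Since $\Lambda r^2\ll1$, we conclude that $I\lesssim a^2$.

\emph{A higher moment.} On $B(0,2r)$ put $\phi=|y|\exp(2\pi\Psi/\gamma_i)=(1+o(1))|y|$. Then
\[
(\gamma_iK_0+\nb^\perp\Psi)\cdot\nb\phi=0,\qquad|\rd_t\phi|\le\Lambda r\phi .
\]
Let $Q=\phi^{60}$, cut off outside $B(0,r)$, and let $\mathcal N=\int Q\rho$. For $y,y'\in B(0,r)$ with $|y'|\le|y|$,
\[
\big|(K_0(y-y')-K_0(y))\cdot\nb Q(y)+(K_0(y'-y)-K_0(y'))\cdot\nb Q(y')\big|\lesssim|y'||y|^{57}.
\]
If $|y'|\le|y|/2$, this holds term by term. Otherwise use $|\nb^2Q|\lesssim|y|^{58}$. Therefore
\[
\dot{\mathcal N}\le\Lambda r\mathcal N+CI^{1/2}\mathcal N^{19/20}+\text{negligible},
\]
and $\mathcal N\le\Lambda a^{20}$. So the mass outside $B(0,a^{1/4}/2)$ is at most $a^4$.

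\emph{The tail.} For $a^{1/4}\le|y|\le r$ we now have
\[
|K_0*\rho(y)-K_0(y)|\lesssim I^{1/2}|y|^{-2}+a^4|y|^{-1}+(a^4\nrm\rho_{L^\infty})^{1/2}\lesssim a^{1/2}.
\]
The density $\rho$ is the law of a diffusion $Y_t$ with noise $\sqrt{2\nu}\,dW$. Apply It\^o's formula to a smoothed version of $(\phi(t,Y_t)-3a^{1/4})_+$, stopped when $|Y_t|=r$. It starts at zero, and its drift is at most $\Lambda a^{2/5}\ll r$. To reach $|Y_t|=r$, its martingale part must exceed $r/4$. By Doob's inequality, this has probability $\lesssim\nu/r^2\ll\nu^{1/2}$. The bootstrap is closed.
\end{proof}

\subsection{Motion of the dipole}\label{s5}

In this subsection $O(\cdot)$ allows a factor $C\lambda^C$. Let $x_1,\dots,x_N$ be the centers of circulation $\gamma$, and $z_\pm$ those of circulation $\pm\Gamma$. Put
\begin{gather*}
y=\frac{z_++z_-}2,\qquad d=|z_+-z_-|,\qquad P=-\Gamma\sJ(z_+-z_-),\qquad\mathbf n=\hat P,\\
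r=\eps^{1/4},\qquad t_*=\eps^{9/8},\qquad\delta_0=\eps^{1/16}.
\end{gather*}
We start with $|P|=\eps p(x)$, and only follow the motion while $x$ is within $3\delta_0$ of the reference path. All centers will stay $\eps^2$-separated, so \eqref{ode} applies. When the dipole is at distance at least $r/2$ from every $x_i$, it gives
\begin{equation}\label{flight}
\dot y=\frac{\kappa\mathbf n}{|P|}+O(r^{-1}),\qquad\dot P=O(\eps^{1/2}),\qquad\gamma\dot x=-\sJ\nb H+O(\eps^{1/2}).
\end{equation}
The point vortex energy is conserved up to $O(\eps^8)$. In this region it equals $H(x)+\kappa\log|P|$, up to a constant and an error $O(\eps/r)$. Hence
\begin{equation}\label{Psize}
|P|=\eps p(x)\,(1+O(\eps^{3/4})).
\end{equation}
So, over distances $O(1)$ in this region, the path of the dipole is straight up to $O(\eps^{1/2})\ll r$.

We say that the dipole is \emph{aimed} along an edge $e=x_j+m-x_i$ if, after a lattice translation,
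\[
|y-x_i|=r,\qquad\mathbf n\cdot(y-x_i)\ge r/2,\qquad\mathbf n\cdot e\ge0,\qquad|b|\le3r/4,
\]
where $b=\mathbf n^\perp\cdot(x_j+m-y)$. If $e$ is clear at the current reference time, the dipole then flies along $e$ and enters $B(x_j+m,r)$ transversally. The \emph{encounter} lasts until it leaves this disc. We call the flight and the encounter a \emph{regular move} if the encounter lasts at most $t_*$.

\begin{lemma}\label{steer}
Among solutions that are aimed along a clear edge $e$ at continuously varying times, the regular moves form a closed set. On this set the exit time is continuous.

Suppose that an interval of such solutions has $b=3r/4$ at one end and $b=-3r/4$ at the other. Let $e'$ be any edge of length at most $4$ that starts where $e$ ends. Then there is a subinterval on which the move is regular and the dipole exits aimed along $e'$. Moreover, the new $b$ takes the two values $\pm3r/4$ at its ends.
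\end{lemma}

\begin{proof}
Translate so that $m=0$. Put $q=y-x_j$, $r_\pm=|z_\pm-x_j|$, $\mathsf r=r_+/r_-$ and $\mathsf g=\gamma/\Gamma=o(1)$. Let $d_0$ be the value of $d$ at entry. We follow the encounter for a time at most $2t_*$.

\emph{No collision.} The three vortices obey the planar point vortex equations, with an added common velocity field of $C^1$ norm $O(1)$ and errors $\eps^{10}$. The planar equations conserve
\[
\gamma x_j+\sJ P,\qquad d\,\mathsf r^{-\mathsf g},\qquad d^2-\mathsf g(r_+^2-r_-^2).
\]
As long as $1/10\le\mathsf r\le10$, we have $r_\pm\gtrsim d+|q|$. The three quantities then have time derivatives $O(1)$, $O(d)$ and $O(\eps r)$. For the last one, note that $r_+^2-r_-^2=2(z_+-z_-)\cdot q$. Thus
\[
d=d_0\,\mathsf r^{\mathsf g}\,(1+O(\eps^{3/4})),
\]
and the third quantity varies by $o(\mathsf gd_0^2)$. Divide it by $\mathsf gd_0^2$. During any passage of $\mathsf r$ from $2$ to $10$, the function
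\[
2\log\mathsf r-(r_+^2-r_-^2)/d^2
\]
would then be constant up to $o(1)$. It is less than $2$ at $\mathsf r=2$. Since $d\ge r_+-r_-$, it is at least $2\log10-11/9>3$ at $\mathsf r=10$. So $\mathsf r$ never reaches $10$. By symmetry it never reaches $1/10$.

\emph{Exit.} By \eqref{flight}, the motion in $\{r/2\le|q|\le r\}$ is almost straight. The last straight piece has impact parameter at most $(3/4+o(1))r$. So at the exit $\mathbf n\cdot q\ge r/2$, and the exit is transversal. The minimum $\mathsf T$ of $2t_*$ and the duration of the encounter is therefore a continuous function of the solution. This proves the first assertion.

\emph{Turning.} Let $\phi$ be a continuous polar angle of $\mathbf n$. The equations of motion give
\[
|\dot\phi|\lesssim\frac\gamma{(d+|q|)^2}+O(1),\qquad\mathbf n\cdot\dot y=\frac{(1+o(1))\Gamma}{2\pi d_0},\qquad\mathbf n\cdot\dot x_j=\frac d{\mathsf g}\dot\phi+O(1).
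\]
The last identity comes from $\frac d{dt}(\gamma x_j+\sJ P)=O(1)$. We also have $|d-d_0|\lesssim\mathsf gd_0$, and $\frac d{dt}(\mathbf n\cdot q)=\mathbf n\cdot\dot y-\mathbf n\cdot\dot x_j+\dot\phi\,\mathbf n^\perp\cdot q$. Hence
\[
\frac{d_0}{\mathsf g}\dot\phi+\frac d{dt}(\mathbf n\cdot q)=\frac{(1+o(1))\Gamma}{2\pi d_0}.
\]
Now $\Gamma t_*/d_0\gg r\ge|\mathbf n\cdot q|$. So an encounter of duration $t_*$ turns the dipole by an angle that tends to infinity as $\nu\to0$.

\emph{Long encounters exist.} Suppose that $\mathsf T<2t_*$ on the whole interval. Follow the angle from $\mathbf n$ to $z_+-x_j$ continuously in time, starting in $(\pi/2,3\pi/2)$ at entry. At the exit it lies in $(-\pi/2,\pi/2)+2\pi k$, and the integer $k$ is constant by continuity. But at the two ends of the interval the dipole passes $x_j$ along almost straight lines, on opposite sides. These give $k=0$ and $k=1$, a contradiction.

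At the ends $\mathsf T=O(\eps r)\ll t_*$, and the deflection is $o(1)$. Move from one end to the first solution with $\mathsf T=t_*$. All moves in between are regular. The exit direction turns by more than $6\pi$, whereas the direction of $e'$ varies by $o(1)$. So on some subinterval the angle between $\mathbf n$ and $e'$ crosses $[-\pi/4,\pi/4]$. There the new $b$ crosses $[-3r/4,3r/4]$, and we restrict once more.
\end{proof}

\emph{Tours.} Write $\cL_k=\sum m_e|e|$. Take each clear edge $2\lceil m_e\varpi/(2\eps)\rceil+2$ times. The resulting multigraph is connected and has even degrees. Fix an Euler circuit in it, starting at the vertex $1$, and call it tour $k$. It has $O(\varpi/\eps)$ edges.

Suppose that the dipole performs tour $k$ by regular moves, between the times $T_k$ and $T_{k+1}$. Put $\xi_k=x(T_k)-X(\bar t_k)$, and suppose that $|\xi_k|\le\delta_0$. By \eqref{flight} and \eqref{Psize}, a move along $e$ lasts $\eps p|e|/\kappa+O(t_*)$. Besides the drift $-\sJ\nb H$, it changes $\gamma x_j$ by $-\sJ(P_{\rm out}-P_{\rm in})$, up to an error $O(t_*)$. Here
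\[
P_{\rm in}=\eps p\,\hat e+O(\eps r),\qquad P_{\rm out}=\eps p\,\hat e'+O(\eps r),
\]
where $e'$ is the next edge. In a single move $x$ changes by $O(\eps)$. So in the whole tour it changes by $O(\varpi)$, and all coefficients may be evaluated at $x(T_k)$.

Around the circuit the impulses add up to $\eps p\,\sJ\sum\nb|e|$. The last exit direction is arbitrary, but it only contributes $O(\eps)$. Since $\nb p=-p\nb H/\kappa$, we obtain
\begin{align*}
\gamma\big(x(T_{k+1})-x(T_k)\big)&=\varpi\,\sJ\nb(p\cL_k)(x(T_k))+O(\varpi\eps^{1/8}),\\
T_{k+1}-T_k&=\varpi\,(p\cL_k)(x(T_k))/\kappa+O(\varpi\eps^{1/8}).
\end{align*}
By Lemma \ref{lengths}, the $\xi_k$ therefore satisfy \eqref{rec} with
\begin{equation}\label{resid}
r_k=O(\delta_0^2),\qquad\text{and}\qquad T_{k+1}-T_k=\varpi(1+O(\delta_0)).
\end{equation}

\begin{proof}[Proof of Proposition \ref{shadow}]
We use the parameters $(\xi_0,\sigma)$ in the cylinder $\mathcal P=\{|\xi_0|\le\delta_0/4\}\times[-1,1]$. Start from $x=X(0)+\xi_0$. Put $y=x_1+r\mathbf n$, with $\mathbf n$ chosen so that the dipole is aimed along the first edge of tour $0$ with $b=3r\sigma/4$.

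Let $\mathcal Z_k$ be the set of parameters with the following properties. The tours $0,\dots,k-1$ are performed by regular moves. For $l<k$ we have $|\xi_l|\le\delta_0$. Finally, either $|\xi_k|\ge\delta_0$ or no tour is left. By Lemma \ref{steer}, the set $\mathcal Z_k$ is closed, and $\xi_0,\dots,\xi_k$ are continuous on it. Put $\mathcal Z=\bigcup\mathcal Z_k$.

Every path in $\mathcal P$ from $\{\sigma=-1\}$ to $\{\sigma=1\}$ meets $\mathcal Z$. Indeed, apply Lemma \ref{steer} move after move, to nested subintervals of the path. Either some parameter has $|\xi_k|\ge\delta_0$ at the end of a tour, or all tours are completed.

Define $\mathsf s=-\dist(\cdot,\mathcal Z)$ on those components of $\mathcal P\setminus\mathcal Z$ that meet $\{\sigma=-1\}$, and $\mathsf s=\dist(\cdot,\mathcal Z)$ elsewhere. This function is continuous and vanishes exactly on $\mathcal Z$. It is nonpositive at $\sigma=-1$ and nonnegative at $\sigma=1$.

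Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. On $\mathcal Z_k$ put
\[
\tilde r_l=\chi\big(\max_{i\le l}|\xi_i|/\delta_0\big)\,r_l\quad(l<k),\qquad\tilde r_l=0\quad(l\ge k).
\]
These definitions agree on overlaps. By Tietze's theorem, $\tilde r$ extends continuously to $\mathcal P$ with $\tilde r_l=O(\delta_0^2)$. By Lemma \ref{inverse}, $|(\mathcal G\tilde r)_l|\le\delta_0/4$ for all $l$. So, by Brouwer's theorem, the map
\[
(\xi_0,\sigma)\mapsto\Big((\mathcal G\tilde r)_0,\ \max\{-1,\min\{1,\sigma-\mathsf s\}\}\Big)
\]
has a fixed point in $\mathcal P$. There $\mathsf s=0$, so the point belongs to some $\mathcal Z_k$. By induction in \eqref{rec}, we have $\xi_l=(\mathcal G\tilde r)_l$ for all $l\le k$, and the cutoff never acts. In particular $|\xi_k|<\delta_0$, so all tours are completed.

For this solution, \eqref{resid} gives $x(t)=X(t)+O(\delta_0)$ on $[0,T-\eta]$. Let $\zeta=\Omega+\curl v^\nu$, which is the periodization of $\sum\gamma_i\rho_i$. Then $|\zeta|\le\nu^{-1/2}/2$ and $\nrm{\zeta_-}_{L^1}\le\Gamma$. By Lemmas \ref{ref}(b) and \ref{cores}, $\nrm{\zeta-\rho}_{H^{-3}}\le L^CN^{-1/2}$. Splitting $K$ at distance $h_0$, we get
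\[
\nrm{v^\nu-w}_{L^1}\le L^Ch_0\le\lambda^{-k_0}.
\]
The cores and the dipole contribute at most $C(N\gamma^2+\Gamma^2)\log(1/a)=o(1)$ to the initial energy. Hence
\[
\nrm{v^\nu(t)}^2\le\nrm{v^\nu(0)}^2=2H(x(0))+o(1)=E+o(1).
\]
Since $\nrm w^2\to E$ and $\int(v^\nu-w)\cdot w\to0$, we conclude that $\nrm{v^\nu-w}\to0$.
\end{proof}

\subsection{Difference estimate}\label{s6}

Take $v^\nu$ from Proposition \ref{shadow}, with $k_0$ large. For a function $g$, let $\theta_g$ solve the second line of \eqref{NS} with velocity $v^\nu$ and with $\theta_g(t_k^*)=g$. Let $g$ and $g'$ be as in \eqref{window}.

\begin{lemma}\label{merge}
In each window contained in $[0,T-\eta]$, and with an absolute constant $C$,
\[
\limsup_{\nu\to0}\nrm{(\theta_g-\vartheta)(t_k^*+\tau)}\le C\eta\,\Delta t .
\]
\end{lemma}

\begin{proof}
In the window write $v^\nu=\bar v+b+\tilde v$, where $b=\nb^\perp\psi$ is the cascade and $\tilde v=W+(v^\nu-w)$. Then $\nrm{\tilde v}_{L^1}\lesssim\lambda^{-1/10}$.

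Fix a time $t$ in the last round. We have $\theta_g(t,x)=\bbE\,g(X_{t_k^*})$, where $X_s$ is the backward stochastic trajectory of $v^\nu$ with $X_t=x$ and noise strength $\sqrt{2\nu}$. For $r\in[0,1]$, let $z_s$ solve $\dot z=Bz$ with $z_{t_k^*}=r\ell\mathbf e$. In round $j$ we have $|z_s|\le C\ell\mu^{-j}$. Let $X'_s$ be the backward trajectory from $x+z_t$ with the same noise, and put $Z=X'-X$. We take $x$ uniformly distributed. By incompressibility, $X_s$ and $X_s'$ are then uniform for each $s$.

We claim that, with probability at least $1-C/M-o(1)$,
\begin{equation}\label{sep}
|Z_s-z_s|\le(CC_v\tau+o(1))\,\ell\mu^{-j(s)}\qquad\text{for all }s\in[t_k^*,t],
\end{equation}
where $j(s)$ is the current round.

\emph{The strips are avoided.} At the beginning of a shear, $X$ lies within $C's_j\ell_j$ of a strip with probability at most $CC's_j$. These probabilities add up to $CC'/M+o(1)$. Since $D_t\phi=b\cdot\nb\phi=0$, the value $\phi(s,X_s)$ changes only through $\tilde v$ and the noise. Its expected oscillation during the shear is $\lesssim\tau_j\lambda^{-1/10}$, and
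\[
\frac{\tau_j\lambda^{-1/10}}{s_j\ell_j}\lesssim\lambda^{-1/10+2\alpha}.
\]
There are $O(J^4)$ shears. So, with the stated probability, $X$ always stays at distance at least $C's_j\ell_j/2$ from the strips. We take the absolute constant $C'$ large. Then, as long as \eqref{sep} holds, the segment $[X,X']$ stays at distance at least $3s_j\ell_j$ from the strips.

\emph{The separation.} The backward propagator of $B$ from round $j'$ to round $j$ has norm at most $C\mu^{j'-j}$. Therefore
\[
\mu^{j(s)}|Z_s-z_s|\le C\int_s^t\mu^{j(s')}\big|v^\nu(X')-v^\nu(X)-BZ\big|\,ds' .
\]
We bootstrap the bound $|Z|\le C\ell\mu^{-j}$. By \eqref{offstrip}, the fields $\bar v$ and $b$ contribute at most $CC_v\tau\ell$. In the rounds $j<J$, the contribution of $\tilde v$ has expectation
\[
\lesssim\sum_{j<J}\mu^j\tau_j\lambda^{-1/10}\to0 .
\]
In the rounds $j\ge J$, the waves contribute $\lesssim J^4\tau_J\lambda^{2/3}\to0$, by \eqref{waves}.

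It remains to treat $v^\nu-w=K*(\zeta-\rho)$ in the rounds $j\ge J$. Let $\chi$ be a smooth cutoff that equals one on the strips and vanishes at distance $s_J\ell_J$ from them. Along the segment $[X,X']$, an integration by parts gives
\[
|\nb K*(\chi(\zeta-\rho))|\pl\nrm{v^\nu-w}_{L^1}.
\]
So this gradient is at most $1$ if $k_0$ is large. Now put $\zeta'=(1-\chi)(\zeta-\rho)$. By Proposition \ref{shadow},
\[
\nrm{\zeta'}_{L^1}\le2\int(1-\chi)\rho+C,\qquad\nrm{\zeta'}_{L^\infty}\le\nu^{-1}.
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\nb K*\zeta'|$. Then
\[
|K*\zeta'(X')-K*\zeta'(X)|\lesssim|Z|\,(\mathcal M(X)+\mathcal M(X')).
\]
For $1<p\le2$ we have $\nrm{\mathcal M}_{L^p}\lesssim(p-1)^{-2}\nrm{\zeta'}_{L^p}$. Taking $p=1+1/\log(1/\nu)$ gives $\nrm{\mathcal M}_{L^1}\lesssim J^8(1+\nrm{\zeta'}_{L^1})$. By \eqref{rhosmall}, the expectation of $\int(\mathcal M(X)+\mathcal M(X'))\,ds$ over these rounds is $\lesssim J^{12}\lambda^{-\alpha}\to0$. Markov's inequality completes the proof of \eqref{sep}.

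\emph{Dissipation.} Apply \eqref{sep} at $s=t_k^*$, and average over $r$. Let $\tilde z$ be $z_t$ for $r=1$. We find
\[
\Big\Vert\int_0^1\theta_g(t,\cdot+r\tilde z)\,dr-\theta_{\mathcal A_\ell g}(t)\Big\Vert\le C\big(M^{-1/2}+C_v\tau\ell\Lip g\big)+o(1).
\]
By the energy inequality, we can choose $t$ in the last round with $\nrm{\nb\theta_g(t)}^2\lesssim(\nu\tau_J)^{-1}$. Since $|\tilde z|\lesssim\mu^{-J^4}\ll(\nu\tau_J)^{1/2}$, the average on the left is $\theta_g(t)+o(1)$ in $L^2$. The equation contracts $L^2$ distances. So \eqref{window} gives $\nrm{\theta_g-\theta_{g'}}\le C\eta\,\Delta t+o(1)$ at time $t$, and hence at all later times.

Finally, we compare $\theta_{g'}$ with $\vartheta$, which is $g'$ transported by $\bar v$. Over the window, the backward trajectories of $v^\nu$ and of $\bar v$ differ in $L^1$ by at most $C\sum\ell_j+o(1)\le CM\ell+o(1)$. Apart from the part due to $b$, the difference tends to zero in probability. Thus
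\[
\nrm{(\theta_{g'}-\vartheta)(t_k^*+\tau)}\le CM\ell\Lip g'+o(1),
\]
and \eqref{window} finishes the proof.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop}]
By Section \ref{s2} and Proposition \ref{shadow}, $\sup_t\nrm{v^\nu-v}^2\le C\eta$. Let $\theta^\nu$ start from $\vartheta(0)$, which is smooth and independent of $\nu$. Outside the windows, $\vartheta$ is a fixed smooth function and $v^\nu-\bar v-\nb^\perp\psi^0\to0$ in $L^\infty_tL^1_x$. Both scalars lie in $[0,1]$. So \eqref{ideal} and an energy estimate give
\[
\frac d{dt}\nrm{\theta^\nu-\vartheta}^2\le2\eta\nrm{\theta^\nu-\vartheta}+o(1).
\]
Across each window the error grows by at most $C\eta\,\Delta t+o(1)$, by Lemma \ref{merge} and $L^2$ contraction. Thus $\nrm{\theta^\nu-\vartheta}\le C\eta$ outside the windows. By \eqref{window}, the windows have total length at most $\eta T$. With \eqref{idealclose}, this proves the estimate.

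For the last assertion, note that $\nu\nrm{\nb v^\nu}\le\nu^{1/2}$, and that $\nrm{v^\nu(t)}^2\to E$ uniformly. The latter implies $\nu\int\nrm{\nb v^\nu}^2dt\to0$. From $\nrm{\nb\theta}_{L^4}^2\lesssim\nrm\theta_{L^\infty}\nrm{\Delta\theta}$ we get $\frac d{dt}\nrm{\nb\theta^\nu}^2\lesssim\nu^{-1}\nrm{\nb v^\nu}^2$. Hence $\nu\nrm{\nb\theta^\nu}\to0$ uniformly as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that \eqref{conv} holds. We use the following result of \cite{LMP}. If planar Navier--Stokes flows with $L^2$-convergent data converge in $L^2((0,T)\times\bbT^2)$ as $\nu\to0$, then the limit conserves energy. This is (i). For smooth convex $\beta$ with bounded derivative, the inequality
\[
\rd_t\beta(\theta^\nu)+\dv(\beta(\theta^\nu)v^\nu)\le\nu\Delta\beta(\theta^\nu)
\]
passes to the limit. Since $\theta$ is bounded, (ii) follows for all convex $\beta$.

Conversely, assume (i) and (ii). Apply Proposition \ref{prop} with $\eta\to0$. A diagonal argument gives solutions for all $\nu$ that satisfy \eqref{conv}; the interval $[T-\eta,T]$ is controlled by the energy. Moreover, $v^\nu\to v$ in $C([0,T''];L^2)$ for each $T''<T$. By (i) and the energy balance, $\nu\int_0^{T''}\nrm{\nb v^\nu}^2dt\to0$. Since $\theta^\nu$ is uniformly bounded, we can pass to the limit in
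\[
\nu|\nb\theta^\nu|^2=-\rd_t\frac{(\theta^\nu)^2}2-\dv\Big(\frac{(\theta^\nu)^2}2v^\nu\Big)+\nu\Delta\frac{(\theta^\nu)^2}2 .
\]
This proves \eqref{diss}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $\eta_q>0$ with $\sum\eta_q^{1/2}$ small. Let $\delta_q$ be given by Proposition \ref{prop} for $\eta_q$ and $T_0=T+1$. For a large integer $k$, the pair
\[
v_0=0,\qquad\theta_0=\tfrac12\big(1+e^{-t}\sin2\pi kx_1\big)
\]
solves \eqref{NS} with viscosity $(2\pi k)^{-2}$, and it is a $\delta_0$-solution on $[0,T+1]$. Apply the proposition repeatedly. At stage $q$, take the viscosity below $1/(q+1)$, and so small that the new flow is a $\delta_{q+1}$-solution.

We obtain smooth solutions on $[0,T]$ with vanishing viscosity. Their data form a Cauchy sequence in $L^2$. Their planar parts are Cauchy in $C_tL^2$, and their vertical parts are Cauchy in $L^2_{t,x}$ and uniformly bounded. The limit $(v,\theta)$ is a strong inviscid limit, so it satisfies (i) and (ii). Now $\nrm{\theta_0(t)}^2=\frac14+\frac18e^{-2t}$, and $\theta$ is as close to $\theta_0$ as we please, independently of $k$. Hence
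\[
\int_0^T\big(\nrm{\theta(0)}^2-\nrm{\theta(t)}^2\big)\,dt>0,
\]
so $D\neq0$. The last statement follows from \eqref{diss}.
\end{proof}

\end{document}
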